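# The multiplier bootstrap of tail copulas without smoothness: validity and optimal rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the direct multiplier bootstrap for the empirical tail copula of a $d$-variate sample, assuming only continuous margins. Up to a small coordinatewise change of time, the bootstrap process is an independent copy of the empirical tail copula process. The error has order $k^{-1/4}(\log k)^{1/2}$, where $k$ is the effective sample size. The bound is uniform over all copulas and all $k\le n$, so it also covers the empirical copula process. No estimator of the sampling distribution has a better worst-case rate.

The proof rests on a Gaussian coupling of the multivariate empirical process with error $n^{-1/2}(\log n)^{d+5/2}$. As an application we obtain confidence bands for nondifferentiable tail copulas, with a uniform bound on the coverage error.

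## 1. Introduction

Let $F$ be a distribution function on $\mathbb R^d$, $d\ge2$, with continuous margins $F_1,\dots,F_d$ and copula $C$. Dependence among its small values is described by the lower tail copula
$$\Lambda(x)=\lim_{t\to\infty}tC(x/t),\qquad x\in\bar{\mathbb R}^d_+=[0,\infty]^d\setminus\{(\infty,\dots,\infty)\},\tag{1.1}$$
when the limit exists. Upper tails are handled by a change of sign. Rank-based estimation of $\Lambda$ goes back to Huang [14] and Schmidt and Stadtmüller [19]. For $d=2$, Bücher and Dette [6] proved weak convergence of the estimator and consistency of two multiplier bootstraps. They require a second-order condition and continuous partial derivatives of $\Lambda$ away from the boundary.

Differentiability fails in max-linear and factor models; see Einmahl, Krajina and Segers [11], who also treat general $d$. Bücher, Segers and Volgushev [7] introduced the hypi-semimetric for such cases. They proved weak convergence of empirical copula and tail dependence processes in that sense, and validated the bootstrap for copulas whose derivatives are continuous almost everywhere. Their results give no rates and are not uniform in the distribution. Recently, Bücher, Choi, Effertz and Volgushev [5] obtained finite-sample linearizations and bootstrap results in high dimensions. Their linearizations assume Hölder continuous first derivatives or bounds on second derivatives, and exclude a neighbourhood of the nonsmooth points.

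This paper has two aims. The first is to remove all assumptions on the copula. With the estimator centred at the pre-limit in (1.1), we show that the direct multiplier bootstrap of [6] is consistent in a Skorokhod metric, uniformly over all $F$, at the rate
$$r_k=k^{-1/4}(\log k)^{1/2}.$$
Neither process needs to converge, because we compare them directly. The second aim is to show that this statement is sharp. The rate $r_k$ is minimax, including the logarithm, and the Skorokhod metric cannot be replaced by the uniform metric. Our constants depend on $d$, so the growing dimensions of [5] are not covered.

The sharp rate requires a Gaussian coupling of the empirical process with error below $r_k$. Couplings with error $n^{-1/2}$, up to logarithms, are due to Komlós, Major and Tusnády [16] for $d=1$ and to Tusnády [21] for the uniform law on the square. The rates known to us for general $d$ are, again up to logarithms, $n^{-1/(4d-2)}$ (Borisov [4]), $n^{-1/(2d)}$ (Massart [17], uniform law) and $n^{-1/6}$ (Dedecker, Merlevède and Rio [8]). We obtain the exponent $1/2$ in every dimension. The proof combines the martingale embedding method of Eldan, Mikulincer and Zhai [12] with an operator norm bound for matrix square roots, and with the dyadic factorization of orthants familiar from discrepancy theory (Matoušek, Nikolov and Talwar [18]).

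Section 2 contains the Gaussian approximations, Section 3 the bootstrap results, and Section 4 the confidence bands. Proofs are given in the Appendix.

## 2. Empirical tail copulas

Let $X_1,\dots,X_n$ be independent with distribution function $F$, and let $2\le k\le n$ be an integer. Put $Y_{ij}=(n/k)F_j(X_{ij})$ and
$$\Lambda_n(x)=\frac nk\,\mathbb P(Y_1\le x),\qquad \tilde\Lambda(x)=\frac1k\sum_{i=1}^n\mathbb I\{Y_i\le x\},\qquad W=\sqrt k(\tilde\Lambda-\Lambda_n).$$
The function $\Lambda_n(x)=(n/k)C(kx/n)$ is defined for negative arguments too, and is 1-Lipschitz in each coordinate.

For weights $c_i\ge0$ with sum $n$, let $F^c_{nj}(s)=n^{-1}\sum_ic_i\mathbb I\{X_{ij}\le s\}$ and
$$\hat\Lambda^c(x)=\frac1k\sum_{i=1}^nc_i\,\mathbb I\{X_{ij}\le (F^{c}_{nj})^-(kx_j/n)\text{ for all }j\}.\tag{2.1}$$
Here $G^-(u)=\inf\{s:G(s)\ge u\}$ and $\inf\emptyset=\infty$. The choice $c_i=1$ gives the empirical tail copula $\hat\Lambda$, and we set
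$$\alpha_n=\sqrt k(\hat\Lambda-\Lambda_n).$$
For $k=n$ this is the empirical copula process.

Write $|x|_*$ for the largest finite coordinate of $x\in\bar{\mathbb R}^d_+$. Let $T_a=\{x:|x|_*\le a\}$ and $\|g\|_{T_a}=\sup_{T_a}|g|$. We work on $T_5$; when $k=o(n)$, larger sets are reached by replacing $k$ with a multiple of $k$. If $\Lambda$ exists, the bias is measured by
$$b_n=\sqrt k\,\|\Lambda_n-\Lambda\|_{T_5}.$$
The assumptions of [6] imply $b_n\to0$.

Unless stated otherwise, constants $K$ depend only on $d$ and, where multipliers occur, on their law. They never depend on $F$, $n$ or $k$. We start with known margins.

**Theorem 2.1.** *On a suitable probability space there is a continuous centred Gaussian field $\mathbb G_n$ on $T_5$, with the covariance of $W$, such that*
$$\mathbb P\big(\|W-\mathbb G_n\|_{T_5}>Kk^{-1/2}(\log k)^{d+5/2}\big)\le K/k.$$

The exponent $1/2$ is best possible, since $W$ has jumps of size $k^{-1/2}$.

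For a function $g$ on $T_5$, let $g_j(t)$ be its value at the point with $j$th coordinate $t$ and all other coordinates $\infty$. Put $g_j(\infty)=0$ and $g_\bullet(x)=(g_j(x_j))_{j\le d}$. The effect of estimating the margins is described by the nonlinear map
$$\Psi(g)(x)=g(x)+\sqrt k\,\big\{\Lambda_n\big(x-k^{-1/2}g_\bullet(x)\big)-\Lambda_n(x)\big\}.\tag{2.2}$$
It is $(d+1)$-Lipschitz for the supremum norm on each $T_a$.

**Theorem 2.2.** *The field of Theorem 2.1 satisfies*
$$\mathbb E\big[1\wedge\|\alpha_n-\Psi(\mathbb G_n)\|_{T_4}\big]\le Kr_k.$$

The limit process in Theorem 2.2 of [6] arises by linearizing (2.2). That step needs derivatives, and we do not take it.

## 3. Multiplier bootstrap approximation

### 3.1. Validity for every copula

Let $\xi_1,\dots,\xi_n$ be i.i.d. nonnegative variables with mean 1 and variance 1, independent of the data. Standard exponential variables and uniform variables on $\{0,2\}$ are examples. Let $\hat\Lambda^\xi$ be (2.1) with $c_i=\xi_i/\bar\xi$, where $\bar\xi=n^{-1}\sum_i\xi_i$; take $c_i=1$ if $\bar\xi=0$. The direct multiplier process of [6] is
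$$\alpha_n^{dm}=\sqrt k(\hat\Lambda^\xi-\hat\Lambda).$$

A *time change* is a map $\lambda(x)=(\lambda_j(x_j))_{j\le d}$ whose components are increasing homeomorphisms of $[0,\infty]$. Adapting Billingsley [2, Sections 12 and 16], we put $w(x)=1\wedge(2-|x|_*)_+$ and
$$\|\lambda\|^\circ=\max_j\sup_{s<t<\infty}\Big|\log\frac{\lambda_j(t)-\lambda_j(s)}{t-s}\Big|,\qquad
\varrho(f,g)=\inf_\lambda\big\{\|\lambda\|^\circ+\sup|wf-(wg)\circ\lambda|\big\}.$$
Let $BL_1$ be the set of functionals bounded by 1 and 1-Lipschitz for the semimetric $\varrho$. The loss of an estimator $\hat P$ of the law of $\alpha_n$ is
$$\mathcal D(\hat P,F)=\sup_{h\in BL_1}\Big|\int h\,d\hat P-\mathbb E_Fh(\alpha_n)\Big|.$$
Outer expectations are used where needed. Let $\hat P^{dm}$ be the conditional law of $\alpha_n^{dm}$ given the data.

**Theorem 3.1.** *Suppose that $\mathbb E\xi_1^8<\infty$. Let $F$ be any distribution function with continuous margins and let $2\le k\le n$. On a suitable probability space there are a copy $\alpha_n'$ of $\alpha_n$, independent of the data, and a time change $\lambda$, determined by $Y_1,\dots,Y_n$, such that*
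$$\mathbb E\big[1\wedge\big(\|\lambda\|^\circ+\|\alpha^{dm}_n-\alpha_n'\circ\lambda\|_{T_3}\big)\big]\le Kr_k.\tag{3.1}$$
*Moreover,*
$$\mathbb E\,\mathcal D(\hat P^{dm},F)\le Kr_k.\tag{3.2}$$
*Without the eighth moment, the left-hand sides of (3.1) and (3.2) still tend to zero as $k\to\infty$, uniformly in $F$ and $n\ge k$.*

If $\alpha_n$ converges weakly in $\ell^\infty(T_4)$ to a continuous process, the time change in (3.1) has no asymptotic effect. This recovers Theorem 3.4 of [6] for our multipliers. That theorem also allows the mean and standard deviation of the multipliers to differ. Remark A.4 shows that they must agree if all copulas are to be covered.

### 3.2. Optimality

**Theorem 3.2.** *There is $k_0$ such that, for all $d\ge2$, all $k_0\le k\le n$ and every estimator $\hat P$ based on $X_1,\dots,X_n$,*
$$\sup_F\mathbb E_F\,\mathcal D(\hat P,F)\ge r_k/200,$$
*where $F$ ranges over the distribution functions with continuous margins.*

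Thus the minimax risk has exact order $r_k$, and the direct multiplier bootstrap attains it.

The next statement shows that the time change is needed. It is an instance of the failure of the bootstrap for directionally differentiable maps, studied by Dümbgen [10] and Fang and Santos [13].

**Proposition 3.3.** *Let $d=2$, $k\to\infty$, $k/n\to0$ and $b_n\to0$. Suppose that $\Lambda$ is not the function $x_1\wedge x_2$ and is not differentiable at some $x\in(0,1]^2$. Then $\alpha_n(x)$ and $\alpha_n^{dm}(x)$ have different unconditional limit laws. In particular, the bootstrap is inconsistent in the uniform metric.*

## 4. Statistical applications

In this section $\mathbb E\xi_1^8<\infty$, the level $\gamma\in(0,1)$ is fixed, and $K$ may depend on $\gamma$.

### 4.1. Bands without assumptions on the copula

**Corollary 4.1.** *Let $\tilde q$ be the conditional $(1-\gamma)$-quantile of $\sup w|\alpha_n^{dm}|$, and let $s_k=k^{-1/4}\log k$. For all $F$ and $2\le k\le n$,*
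$$\mathbb P(\sup w|\alpha_n|\le\tilde q+s_k)\ge1-\gamma-Kk^{-1/4},$$
$$\mathbb P(\sup w|\alpha_n|<\tilde q-s_k)\le1-\gamma+Kk^{-1/4}.$$

For $k=n$ the suprema equal the unweighted suprema over $[0,1]^d$. We then obtain a confidence band for $C$ that is asymptotically valid uniformly over all copulas.

### 4.2. Bands for a tail copula

Tail copulas are concave and homogeneous, and this makes the margin $s_k$ unnecessary. Let $\hat q$ be the conditional $(1-\gamma)$-quantile of $\|\alpha^{dm}_n\|_{T_1}$.

**Theorem 4.2.** *Suppose that $\Lambda$ exists and that $\kappa\le\Lambda(1,1,\infty,\dots,\infty)\le1-\kappa$ for some $\kappa>0$. Then, with $K$ depending also on $\kappa$,*
$$\Big|\mathbb P\big(\sqrt k\,\|\hat\Lambda-\Lambda\|_{T_1}\le\hat q\big)-(1-\gamma)\Big|\le K\big\{k^{-1/4}(\log k)^{3/4}+b_n\big\}.$$

The condition only asks that one pair of coordinates be neither tail independent nor completely tail dependent. So when $b_n\to0$ the band is asymptotically exact in max-linear models satisfying this condition, although the bootstrap fails at individual points by Proposition 3.3.

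## Appendix A: Proofs

By enlarging $K$ we may assume that $k$ is large. We discard the null event that some $Y_{ij}$ vanishes or that ties occur within a coordinate. Write $\|g\|=\|g\|_{T_5}$, write $\|\cdot\|_p$ for the $L^p$ norm, and put
$$\omega_g(\delta)=\sup\{|g(x)-g(y)|:x,y\in T_5,\ |x-y|_\infty\le\delta\},$$
with $\infty-\infty=0$. The set $I=\{i:\min_jY_{ij}\le5\}$ satisfies $\mathbb E|I|\le5dk$.

For a VC-subgraph class, the $L^2$ norm of the supremum of the empirical process is at most a constant, depending on the VC index, times the $L^2$ norm of the envelope [22, Theorems 2.6.7 and 2.14.1]. Hence, for square integrable $u(\xi_1)$,
$$\Big\|\sup_{x\in T_5}\Big|\frac1{\sqrt k}\sum_i\big(u(\xi_i)\mathbb I\{Y_i\le x\}-\mathbb E[u(\xi_i)\mathbb I\{Y_i\le x\}]\big)\Big|\Big\|_2\le K\|u(\xi_1)\|_2.\tag{A.1}$$
In particular, $\mathbb E\|W\|^2\le K$.

### A.1. Proof of Theorem 2.1

Let $L=\lceil\log_2(5k^3)\rceil$. Consider the dyadic subintervals of $(0,5]$ of levels $0,\dots,L$, together with $(0,\infty]$. Call any product of $d$ such intervals a *box*, except $(0,\infty]^d$. Let $\varphi(y)$ be the vector of indicators of all boxes at $y$.

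Call $x\in T_5$ a *grid point* if its finite coordinates are multiples of $5\cdot2^{-L}$. Then $(0,x]$ is a disjoint union of at most $(L+1)^d$ boxes. So there is a 0–1 vector $\psi_x$ with
$$\mathbb I\{Y_i\le x\}=\langle\psi_x,\varphi(Y_i)\rangle,\qquad|\psi_x|,\ |\varphi(Y_i)|\le\beta:=(L+2)^{d/2}.\tag{A.2}$$
Also $\varphi(Y_i)=0$ for $i\notin I$. The numbers of boxes, of grid points and of values of $\varphi$ are all at most $m=k^{4d}$. Put $p=\log m$.

Proposition B.2, applied to the vectors $\varphi(Y_i)$, gives a Gaussian vector $G$ such that, at every grid point,
$$\|\sqrt k\,W(x)-\langle\psi_x,G\rangle\|_p\le K\beta^2p^{5/2}.$$
By Markov's inequality and a union bound, all these differences are at most $e^2K\beta^2p^{5/2}$ in absolute value, outside an event of probability $me^{-2p}=1/m$. Define $\mathbb G_n(x)=k^{-1/2}\langle\psi_x,G\rangle$ on the grid, and extend it to $T_5$ using the conditional Gaussian law.

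Since $\operatorname{Var}(\mathbb G_n(x)-\mathbb G_n(y))\le d|x-y|_\infty$, Dudley's entropy bound [22, Corollary 2.2.8] gives a continuous version with
$$\mathbb E\,\omega_{\mathbb G_n}(\delta)\le K\sqrt{\delta\log(e/\delta)},\qquad0<\delta\le1.\tag{A.3}$$
Thus $\omega_{\mathbb G_n}(k^{-3})\le\sqrt{(\log k)/k}$ with probability at least $1-K/k$. A union bound shows that, with probability at least $1-K/k$,
$$\text{for each $j$, no dyadic interval of level $L$ contains two of }Y_{1j},\dots,Y_{nj}.\tag{A.4}$$
On this event, rounding $x$ down to the grid changes $W(x)$ by at most $2d/\sqrt k$. The theorem follows. ∎

### A.2. Proof of Theorem 2.2

Call $g$ *regular* if it vanishes whenever a coordinate is zero and
$$\omega_g(\delta)\le K_0\sqrt{\delta\log k}\qquad\text{for all }\delta\ge k^{-1/2}.$$
Here $K_0=K_0(d)$ is a sufficiently large constant. A regular function satisfies $\|g\|\le K\sqrt{\log k}$, and $\omega_g(M/\sqrt k)\le K_0\sqrt M\,r_k$ for $M\ge1$.

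**Lemma A.1.** *$W$ is regular with probability at least $1-K/k$.*

*Proof.* Let $x,y\in T_5$ have their finite coordinates in $k^{-1}\mathbb Z$, with $|x-y|_\infty=\delta<\infty$. Then $\sqrt k(W(x)-W(y))$ is a sum of independent centred variables bounded by 2, with total variance at most $dk\delta$. There are at most $(5k+2)^{2d}$ such pairs. By Bernstein's inequality, with probability at least $1-K/k$ all of them satisfy
$$|W(x)-W(y)|\le K\sqrt{(\delta\vee k^{-1/2})\log k}.$$
For general $x$, let $x^-$ and $x^+$ be its lower and upper roundings to $k^{-1}\mathbb Z$. Monotonicity gives $W(x^-)-d/\sqrt k\le W(x)\le W(x^+)+d/\sqrt k$, which extends the bound to $T_5$. ∎

The next lemma is a deterministic form of the usual quantile decomposition of rank processes; compare [7, (4.2)].

**Lemma A.2.** *For weights as in (2.1), let $H(x)=k^{-1}\sum_ic_i\mathbb I\{Y_i\le x\}$ and $f=\sqrt k(H-\Lambda_n)$. Suppose that*
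$$\|f-g\|\le\eta,\qquad\max_{i\in I}c_i\le\eta\sqrt k,\qquad\|g\|+2\eta\le M\le\sqrt k.$$
*Then*
$$\|\sqrt k(\hat\Lambda^c-\Lambda_n)-\Psi(g)\|_{T_4}\le(d+1)\{\omega_g(M/\sqrt k)+2\eta\}.$$

*Proof.* Put $q_j(t)=H_j^-(t)$ for $0<t\le n/k$, and $q_j(t)=t$ otherwise. Then $\hat\Lambda^c=H\circ q$.

For $t\le4$ we have $q_j(t)\le5$. This is clear if $n/k\le5$, and otherwise it follows from $H_j(5)=5+f_j(5)/\sqrt k\ge4$. The jumps of $H_j$ in $[0,5]$ are at most $\eta/\sqrt k$, so
$$0\le\sqrt k\{q_j(t)-t\}+f_j(q_j(t))\le\eta.$$
This also holds for $t=0$ and for $t>n/k$, where $f_j(t)=0$. It gives first $|q_j(t)-t|\le M/\sqrt k$, and then
$$|\sqrt k\{q_j(t)-t\}+g_j(t)|\le\omega_g(M/\sqrt k)+2\eta.$$
Insert these bounds in the identity
$$\sqrt k(\hat\Lambda^c-\Lambda_n)=f\circ q+\sqrt k(\Lambda_n\circ q-\Lambda_n)$$
and use the Lipschitz property of $\Lambda_n$. ∎

Now take $c_i=1$, $g=W$, $\eta=k^{-1/2}$ and $M=1+\|W\|$. If $W$ is regular, we get $\|\alpha_n-\Psi(W)\|_{T_4}\le K\sqrt M\,r_k$. Since $\mathbb EM\le K$ and $\Psi$ is Lipschitz, Theorem 2.2 follows from Theorem 2.1. ∎

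### A.3. Proof of Theorem 3.1

With $c_i=\xi_i/\bar\xi$, put $W^\xi(x)=k^{-1/2}\sum_i(c_i-1)\mathbb I\{Y_i\le x\}$. Write $X$ for the sample. Primes denote quantities computed from a second sample $X'$.

**Lemma A.3.** *There is a copy $X'$ of $X$, independent of $X$, such that*
$$\eta:=\|W^\xi-W'\|+k^{-1/2}\big(1+\max_{i\in I}c_i\big)$$
*tends to zero in probability as $k\to\infty$, uniformly in $F$ and $n\ge k$. If $\mathbb E\xi_1^8<\infty$, then $\mathbb P(\eta>Kk^{-1/4})\le Kk^{-1/2}$.*

*Proof. Step 1: truncation.* Let $\varepsilon_i$ be the variable $\lfloor k(\xi_i\wedge k^{1/5})\rfloor/k$, standardized to mean 0 and variance 1. It takes at most $k^2$ values, and $|\varepsilon_i|\le2k^{1/5}$. The number $\delta_k=\|\xi_1-1-\varepsilon_1\|_2$ tends to zero. If $\mathbb E\xi_1^8<\infty$, then $\delta_k\le Kk^{-3/5}$.

Put $\chi=\mathbb I\{n\le k^2\}$ and
$$V(x)=k^{-1/2}\sum_i\varepsilon_i\big(\mathbb I\{Y_i\le x\}-\chi\tfrac kn\Lambda_n(x)\big).$$
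Then
$$\bar\xi W^\xi-V=k^{-1/2}\sum_i(\xi_i-1-\varepsilon_i)\big(\mathbb I\{Y_i\le\cdot\}-\chi\tfrac kn\Lambda_n\big)-(\bar\xi-1)\{W+(1-\chi)\sqrt k\Lambda_n\}.$$
By (A.1), the independence of $\xi$ and $X$, and the relations $\|\Lambda_n\|\le5$ and $\|\bar\xi-1\|_2=n^{-1/2}$,
$$\big\|\,\|\bar\xi W^\xi-V\|\,\big\|_2\le K(\delta_k+k^{-1/2}).\tag{A.5}$$

*Step 2: coupling.* In the notation of Section A.1, let
$$z_i=\varphi(Y_i)-\chi\mathbb E\varphi(Y_1),\qquad\hat\Sigma=\sum_iz_iz_i^\top,\qquad\Sigma=n\operatorname{Cov}\varphi(Y_1).$$
At grid points, $\sqrt k\,V(x)=\langle\psi_x,\sum_i\varepsilon_iz_i\rangle$. With probability at least $1-5d/k$, at most $k^2$ of the $z_i$ are nonzero. Call this event $A$.

Let $Z$ be a standard normal vector independent of $X$. Given $X$, on $A$, use Proposition B.2 to couple the multipliers with $Z$ so that $\sum_i\varepsilon_iz_i$ is matched to $\hat\Sigma^{1/2}Z$. Off $A$, draw the multipliers independently. The array $(z_i)$ has finitely many values, so this construction is measurable. The conditional law of the multipliers given $X$ is the prescribed one.

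Proposition B.2 also couples $X'$ with $Z$ so that $\sum_i(\varphi(Y_i')-\mathbb E\varphi(Y_1))$ is matched to $\Sigma^{1/2}Z$. Draw $X'$ from its conditional law given $Z$. Then $X'$ is independent of $X$.

We have $\|\mathbb E\hat\Sigma\|_{op}\le5dk\beta^2$ and
$$\|\mathbb E\hat\Sigma-\Sigma\|_{op}=(1-\chi)\,n\,|\mathbb E\varphi(Y_1)|^2\le25d^2\beta^2.$$
Positive semidefinite matrices satisfy $\|P^{1/2}-Q^{1/2}\|_{op}\le\|P-Q\|_{op}^{1/2}$. Together with Lemma B.1, this gives
$$\big\|\,\|\hat\Sigma^{1/2}-\Sigma^{1/2}\|_{op}\big\|_p\le K\beta p^{3/2}.$$
Since $Z$ is independent of $\hat\Sigma$, we get $\|\langle\psi_x,(\hat\Sigma^{1/2}-\Sigma^{1/2})Z\rangle\|_p\le K\beta^2p^2$. Adding the three errors, at every grid point
$$\|\mathbb I_A\sqrt k\,(V-W')(x)\|_p\le Kk^{1/5}\beta^2p^{5/2}.$$
Under (A.4), rounding down to the grid changes $V$ by at most $4dk^{-3/10}$. Arguing as in Section A.1, with probability at least $1-K/k$,
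$$\|V-W'\|\le Kk^{-3/10}(\log k)^{d+5/2}\le Kk^{-1/4}.\tag{A.6}$$

*Step 3: conclusion.* Write
$$\bar\xi(W^\xi-W')=(\bar\xi W^\xi-V)+(V-W')+(1-\bar\xi)W'.$$
The first two terms are controlled by (A.5), with Chebyshev's inequality, and by (A.6). For the third, Lemma A.1 gives $\|W'\|\le K\sqrt{\log k}$ outside an event of probability $K/k$. Also $\mathbb P(|\bar\xi-1|>k^{-1/3})$ is at most $k^{-1/3}$, and at most $Kk^{-2/3}$ if the fourth moment is finite.

Finally, $\mathbb P(\max_{i\in I}\xi_i>s)\le5dk\,\mathbb P(\xi_1>s)$. This tends to zero when $s$ is a fixed positive multiple of $\sqrt k$. Under the eighth moment it is at most $K/k$ for $s=k^{1/4}$. ∎

Let $\Omega_0$ be the event that $W$ and $W'$ are regular and $\eta\le1$. Put
$$M=2+\|W\|+\|W'\|,\qquad\Delta=\sqrt M\,r_k+\eta.$$
Then $\mathbb EM\le K$, and $M\le K\sqrt{\log k}$ on $\Omega_0$. Apply Lemma A.2 with $(f,g)$ equal to $(W,W)$, $(W',W')$ and $(W+W^\xi,W+W')$. On $\Omega_0$, uniformly on $T_4$,
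$$\begin{gathered}\alpha_n=\Psi(W)+O(\Delta),\qquad\alpha_n'=\Psi(W')+O(\Delta),\\ \alpha_n^{dm}=\Psi(W+W')-\Psi(W)+O(\Delta).\end{gathered}\tag{A.7}$$

We now define the time change. If $W$ is not regular, let $\lambda$ be the identity. Otherwise, let $\bar W_j$ interpolate $W_j$ linearly between the multiples of $k^{-1/2}$, and set
$$\lambda_j(t)=t-k^{-1/2}\bar W_j(t\wedge4).$$
We have $\lambda_j(0)=0$, and the slopes of $\lambda_j$ differ from 1 by at most $\omega_W(k^{-1/2})\le K_0r_k$. So $\lambda$ is a time change with $\|\lambda\|^\circ\le Kr_k$. It moves each coordinate by at most $\|W\|/\sqrt k$, and
$$\sqrt k\,\big|\lambda(x)-\{x-k^{-1/2}W_\bullet(x)\}\big|_\infty\le K_0r_k,\qquad x\in T_4.\tag{A.8}$$

Let $x\in T_3$ and $y=x-k^{-1/2}W_\bullet(x)$. The definition (2.2) gives the exact identity
$$\Psi(W+W')(x)-\Psi(W)(x)=W'(x)+\sqrt k\,\{\Lambda_n(y-k^{-1/2}W'_\bullet(x))-\Lambda_n(y)\}.$$
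By (A.8), replacing $y$ with $\lambda(x)$ costs $O(r_k)$. Replacing the argument of $W'$ and $W'_\bullet$ with $\lambda(x)$ costs at most $(d+1)\omega_{W'}(M/\sqrt k)=O(\Delta)$. The resulting expression is $\Psi(W')(\lambda(x))$, and $\lambda(x)\in T_4$. Hence
$$\|\alpha_n^{dm}-\alpha_n'\circ\lambda\|_{T_3}\le K\Delta\qquad\text{on }\Omega_0.\tag{A.9}$$

Outside $T_3$, both $w$ and $w\circ\lambda$ vanish. On $T_3$ we have
$$|w-w\circ\lambda|\,|\alpha_n'\circ\lambda|\le KM^2/\sqrt k\le Kr_k.$$
Therefore
$$\varrho(\alpha_n^{dm},\alpha_n')\le K\Delta\qquad\text{on }\Omega_0.\tag{A.10}$$
Since $\alpha_n'$ is independent of $X$,
$$\mathcal D(\hat P^{dm},F)\le\mathbb E\big[K\Delta\,\mathbb I_{\Omega_0}+2\,\mathbb I_{\Omega_0^c}\mid X\big].$$
All assertions follow by taking expectations and using Lemmas A.1 and A.3. ∎

### A.4. Proof of Theorem 3.2

Only the first two coordinates matter. We let the other coordinates of each observation equal the first, and set the other arguments of all functions to $\infty$. Put
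$$\theta=\tfrac1{10},\qquad u=\theta/\sqrt k,\qquad m=\lfloor k^{1/4}\rfloor,$$
and, for $1\le l\le m$, let $a_l=\frac14+\frac{l-1}{4m}$ and $J_l=[a_l,a_l+u]$.

Under $P_0$, let $X_{i1}$ be uniform on $[0,n/k]$. Under $P_l$, multiply this density by $1+r_kv_l$, where $v_l=\mathbb I_{J_l}-\mathbb I_{J_l+u}$. In all cases, $X_{i2}$ is obtained from $X_{i1}$ by reflecting each of $J_1,\dots,J_m$ about its midpoint and fixing all other points. The margins are continuous.

*The hypotheses cannot be distinguished.* The $v_l$ have mean zero and disjoint supports. So the likelihood ratios $L_l=dP_l/dP_0$ of the sample satisfy $\mathbb E_0L_lL_{l'}=1$ for $l\ne l'$, and
$$\mathbb E_0L_l^2=(1+2r_k^2uk/n)^n\le k^{2\theta}=k^{1/5}.$$
The $\chi^2$-divergence of $\bar P=m^{-1}\sum_{l\ge1}P_l$ from $P_0$ is thus at most $k^{1/5}/m\to0$. For large $k$ their total variation distance is at most $1/2$.

*The laws of $\alpha_n$ are separated.* Consider the pyramid of height $s/2$,
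$$\Pi_{a,s}(x)=\min(x_1-a,\ x_2-a,\ a+s-x_1,\ a+s-x_2)_+.$$
Under $P_l$, let $u_j=u(1+r_k\mathbb I\{j=l\})$. On the $Y$-scale the reflected intervals are $[a_j,a_j+u_j]$. Hence
$$\Lambda_n(x)=x_1\wedge x_2-\sum_j\Pi_{a_j,u_j}(x)\qquad\text{on }[0,n/k]^2.$$
Let $k\hat a_j$ and $k\hat u_j$ be the numbers of $X_{i1}$ below $J_j$ and in $J_j$. The ranks of the two coordinates agree, except that they are reversed within each of these blocks. So the same formula, with $\hat a_j$ and $\hat u_j$, gives $\hat\Lambda$ at points with coordinates in $k^{-1}\mathbb Z$. It follows that
$$\Big|\alpha_n-\sqrt k\sum_j(\Pi_{a_j,u_j}-\Pi_{\hat a_j,\hat u_j})\Big|\le\frac2{\sqrt k}\qquad\text{on }[0,\infty)^2.\tag{A.11}$$

The functional $h(f)=1\wedge(\sup_{[0,\infty)^2}wf-\theta/2)_+$ belongs to $BL_1$. Under $P_0$, (A.11) gives $h(\alpha_n)\le2/\sqrt k$.

Under $P_l$, $l\ge1$, evaluate (A.11) at $(t,t)$, where $t=a_l+u_l/2\in[1/4,1/2]$. We get
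$$h(\alpha_n)\ge\theta r_k/2-2/\sqrt k$$
unless $\hat a_j<t<\hat a_j+\hat u_j$ for some $j$. In that case the $\lceil kt\rceil$th order statistic $Y^*$ of the $Y_{i1}$ lies in $\bigcup_j[a_j,a_j+u_j]$.

By the normal approximation to the binomial law, $\sqrt k(Y^*-t)$ is approximately centred normal with variance $t(1-kt/n)\in[3/16,1/2]$, uniformly in $n$ and $l$. On this scale the $l$th interval has length $\theta(1+r_k)$, and the distance to all other intervals tends to infinity. The exceptional event therefore has probability at most $1/2$ for large $k$. Consequently
$$\mathbb E_lh(\alpha_n)-\mathbb E_0h(\alpha_n)\ge r_k/40-3/\sqrt k\ge g:=r_k/50.$$

*Conclusion.* Let $\tau=\int h\,d\hat P-\mathbb E_0h(\alpha_n)$. The risk under $P_0$ plus the average risk under $P_1,\dots,P_m$ is at least
$$\int\tau_+\,dP_0+\int(g-\tau)_+\,d\bar P\ge g\int\min(dP_0,d\bar P)\ge g/2.$$
So one of the risks is at least $g/4=r_k/200$. ∎

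**Remark A.4.** For multipliers with mean $\mu$ and variance $\sigma^2$, the process used in [6] is $(\mu/\sigma)\sqrt k(\hat\Lambda^\xi-\hat\Lambda)$. Take $k=n$ and the law $P_0$ with a single reflected interval. As in (A.11), each of $\alpha_n$ and $\sqrt k(\hat\Lambda^\xi-\hat\Lambda)$ is, up to $o_{\mathbb P}(1)$, a difference of two pyramids of height $\theta/2$. Their displacement, multiplied by $\sqrt k$, has a nondegenerate normal limit. The limit laws of both suprema thus have right endpoint $\theta/2$. Consistency for all copulas therefore forces $\mu=\sigma$.

### A.5. Proof of Proposition 3.3

The spectral representation of the stable tail dependence function [9, Section 6.1] and inclusion–exclusion give, for any $d$,
$$\Lambda(x)=\int\min_{j:\,x_j<\infty}(x_js_j)\,\nu(ds).\tag{A.12}$$
Here $\nu$ is a measure on the unit simplex with $\int s_j\,\nu(ds)=1$ for all $j$. We use (A.12) to define $\Lambda$ at negative arguments too. As a function of its finite coordinates, $\Lambda$ is then concave, positively homogeneous, and nondecreasing and 1-Lipschitz in each coordinate.

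Let $\dot\Lambda(v)$ be the directional derivative of $\Lambda$ at $x$. It is concave and positively homogeneous, but not linear. By Lindeberg's theorem, $(W(x),W_\bullet(x))$ converges in law to a centred Gaussian vector $(U_0,U)$.

The covariance matrix of $U$ has determinant $x_1x_2-\Lambda(x)^2$. Since $\Lambda(x)\le x_1\wedge x_2$, it can vanish only if $x_1=x_2$ and $\Lambda(1,1)=1$. This would make $\Lambda$ the excluded function. So $U$ is nondegenerate, and
$$\mu:=\mathbb E\dot\Lambda(U)=\tfrac12\mathbb E\{\dot\Lambda(U)+\dot\Lambda(-U)\}<0.$$
Let $(U_0',U')$ be an independent copy of $(U_0,U)$. By (A.7), the limits of $\alpha_n(x)$ and $\alpha_n^{dm}(x)$ are
$$U_0+\dot\Lambda(-U)\qquad\text{and}\qquad U_0'+\dot\Lambda(-U-U')-\dot\Lambda(-U).$$
Their means are $\mu$ and $(\sqrt2-1)\mu$, which differ. ∎

### A.6. Proof of Corollary 4.1

The event $\Omega_1=\Omega_0\cap\{\eta\le Kk^{-1/4}\}$ has probability at least $1-Kk^{-1/2}$. On it, $\Delta\le Kk^{-1/4}(\log k)^{3/4}$. By Markov's inequality, the event
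$$\Omega_2=\{\mathbb P(\Omega_1^c\mid X)\le k^{-1/4}\}$$
has probability at least $1-Kk^{-1/4}$.

By (A.10), $\sup w|\alpha_n^{dm}|$ and $\sup w|\alpha_n'|$ differ by at most $s_k$ on $\Omega_1$. Let $Q$ be the quantile function of $\sup w|\alpha_n|$. As $\alpha_n'$ is independent of $X$, on $\Omega_2$ we have
$$Q(1-\gamma-k^{-1/4})-s_k\le\tilde q\le Q(1-\gamma+k^{-1/4})+s_k.$$
Both claims follow. ∎

### A.7. Proof of Theorem 4.2

Let $\epsilon=k^{-1/4}(\log k)^{3/4}+b_n$, which we may assume to be small. Define $\Gamma$ by (2.2), with the function (A.12) in place of $\Lambda_n$, and put
$$\mathcal N(g)=\sup_{x\in T_1}\max\{-\Gamma(g)(x),\,-\Gamma(-g)(x)\}.$$
Since $\Lambda$ is concave, $\mathcal N$ is convex. It is also $(d+1)$-Lipschitz, and $\mathcal N(0)=0$.

*Step 1: reduction to $\mathcal N$.* We work on $\Omega_1$. By (A.8), replacing $x-k^{-1/2}W_\bullet(x)$ with $\lambda(x)\in T_5$ costs $O(\epsilon)$ in both $\Psi(W)$ and $\Gamma(W)$. So (A.7) and the definition of $b_n$ give $\alpha_n=\Gamma(W)+O(\epsilon)$ on $T_4$. Likewise $\alpha_n'=\Gamma(W')+O(\epsilon)$.

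Let $g$ be regular, $x\in T_1$ and $|s-1|\le M/\sqrt k$. Homogeneity gives
$$\Gamma(g)(sx)=g(sx)+s\sqrt k\,\{\Lambda(x-s^{-1}k^{-1/2}g_\bullet(sx))-\Lambda(x)\}=\Gamma(g)(x)+O(\epsilon).$$
The set $\lambda(T_1)$ lies between $(1-M/\sqrt k)T_1$ and $(1+M/\sqrt k)T_1$. Hence, for either sign,
$$\sup_{\lambda(T_1)}\pm\Gamma(g)=\sup_{T_1}\pm\Gamma(g)+O(\epsilon).\tag{A.13}$$

For $y=\lambda(x)$, (A.8) and regularity give $y+k^{-1/2}W_\bullet(y)=x+O(\epsilon/\sqrt k)$. Consequently
$$\Gamma(W)(x)=W(y)+\sqrt k\{\Lambda(y)-\Lambda(x)\}+O(\epsilon)=-\Gamma(-W)(y)+O(\epsilon).$$
With (A.13), this yields $\|\Gamma(W)\|_{T_1}=\mathcal N(W)+O(\epsilon)$. The same holds for $W'$, using the time change built from $W'$. Combining these facts with (A.9) and (A.13), on $\Omega_1$ we obtain
$$\sqrt k\,\|\hat\Lambda-\Lambda\|_{T_1}=\mathcal N(W)+O(\epsilon),\qquad\|\alpha_n^{dm}\|_{T_1}=\mathcal N(W')+O(\epsilon).\tag{A.14}$$

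*Step 2: nondegeneracy.* Let $\Phi(t)=\mathbb P(\mathcal N(\mathbb G_n)\le t)$. Take $x=(1,1,\infty,\dots,\infty)$ and a supergradient $(a_1,a_2)$ of $\Lambda$ at $x$. Then $a_j\ge0$ and $a_1+a_2=\Lambda(x)$. Concavity gives
$$\mathcal N(g)\ge|g(x)-a_1g_1(1)-a_2g_2(1)|.$$
The variable $\mathbb I\{Y_1\le x\}-a_1\mathbb I\{Y_{11}\le1\}-a_2\mathbb I\{Y_{12}\le1\}$ equals $1-\Lambda(x)\ge\kappa$ on $\{Y_1\le x\}$, and is nonpositive elsewhere. So for $g=\mathbb G_n$ the linear form above has variance at least
$$\Lambda_n(x)(1-\Lambda_n(x))\kappa^2\ge\kappa^4/4.$$
Thus $\Phi(2t_0)\le(1-\gamma)/2$ for some $t_0=t_0(\kappa,\gamma)>0$.

*Step 3: $\Phi$ is Lipschitz on $[t_0,\infty)$.* Given $s>0$, use (A.3) to choose $\delta=\delta(d,s)$ with $\mathbb P(\omega_{\mathbb G_n}(\delta)\le s)\ge1/2$. Under a centred Gaussian law, a symmetric convex set and a symmetric slab are nonnegatively correlated (the Khatri–Šidák inequality [15]). Apply this successively to the slabs $\{|\mathbb G_n(x)|\le s\}$, with $x$ in a $\delta$-net of $T_5$. Since $\operatorname{Var}\mathbb G_n(x)\le5$, we get $\mathbb P(\|\mathbb G_n\|\le2s)\ge c(d,s)>0$. Hence $\Phi(t_0/2)\ge1/K$.

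Gaussian measures are log-concave [3] and $\mathcal N$ is convex, so $\log\Phi$ is concave. For $t\ge t_0$ and $v>0$ this gives
$$\Phi(t+v)-\Phi(t)\le\log\frac{\Phi(t+v)}{\Phi(t)}\le\frac{2v}{t_0}\log\frac1{\Phi(t_0/2)}\le Kv.$$

*Step 4: coverage.* By (A.14), Theorem 2.1 and Step 3, the distribution function of $\sqrt k\|\hat\Lambda-\Lambda\|_{T_1}$ is within $K_1\epsilon$ of $\Phi$ on $[2t_0,\infty)$, for a suitable constant $K_1$. On $\Omega_2$, the same is true of the conditional distribution function of $\|\alpha_n^{dm}\|_{T_1}$.

Choose $t_\pm>2t_0$ with $\Phi(t_\pm)=1-\gamma\pm2K_1\epsilon$. Then $t_-<\hat q\le t_+$ on $\Omega_2$. The coverage probability therefore differs from $1-\gamma$ by at most $3K_1\epsilon+\mathbb P(\Omega_2^c)\le K\epsilon$. ∎

## Appendix B: Auxiliary results

In this appendix the constants $K$ are absolute.

**Lemma B.1.** *Let $v_1,\dots,v_n$ be independent random vectors in $\mathbb R^N$ with $|v_i|\le1$. Put $A=\sum_iv_iv_i^\top$ and $B=\mathbb EA$. For $p\ge2\vee\log N$,*
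$$\big\|\,\|A^{1/2}-B^{1/2}\|_{op}\big\|_p\le K\sqrt p\,\log(e+\|B\|_{op}).$$

*Proof.* We use the matrix Bernstein inequality [20, Theorem 1.4]. If $M_i$ are independent centred symmetric $N\times N$ matrices with $\|M_i\|_{op}\le R$ and $\|\sum_i\mathbb EM_i^2\|_{op}\le\sigma^2$, then
$$\mathbb P\Big(\Big\|\sum_iM_i\Big\|_{op}\ge t\Big)\le2N\exp\Big(-\frac{t^2/2}{\sigma^2+Rt/3}\Big).$$
Consequently the $L^p$ norm of $\|\sum_iM_i\|_{op}$ is at most $K(\sigma\sqrt p+Rp)$.

For $s>0$, apply this to $E_s=(B+s)^{-1/2}(A-B)(B+s)^{-1/2}$. Since $|(B+s)^{-1/2}v_i|^2\le1/s$, we may take $R=1/s$, and $\sum_i\mathbb EM_i^2\preceq s^{-1}B(B+s)^{-1}$. Therefore
$$\big\|\,\|E_s\|_{op}\big\|_p\le K\Big\{\sqrt{\frac ps\Big(1\wedge\frac{\|B\|_{op}}s\Big)}+\frac ps\Big\}.\tag{B.1}$$

Next,
$$(B+s)^{-1}-(A+s)^{-1}=(B+s)^{-1/2}\{\mathrm{Id}-(\mathrm{Id}+E_s)^{-1}\}(B+s)^{-1/2}.$$
If $\|E_s\|_{op}\le1/2$, this matrix has norm at most $2\|E_s\|_{op}/s$. Its norm is always at most $1/s$, because both resolvents lie between $0$ and $s^{-1}\mathrm{Id}$. The formula
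$$A^{1/2}-B^{1/2}=\frac1\pi\int_0^\infty s^{1/2}\{(B+s)^{-1}-(A+s)^{-1}\}\,ds$$
now gives
$$\|A^{1/2}-B^{1/2}\|_{op}\le\int_0^ps^{-1/2}\,ds+2\int_p^\infty s^{-1/2}\|E_s\|_{op}\,ds.$$
Take $L^p$ norms, insert (B.1) and integrate. ∎

The next proof follows Eldan, Mikulincer and Zhai [12] in replacing the instantaneous covariance of an embedded sum by its mean. They bound the Euclidean norm of the error, which costs a factor $\sqrt N$. Lemma B.1 lets us bound each linear functional of the error at a polylogarithmic cost.

**Proposition B.2.** *Let $m\ge8$ and $N\le m$. Let $Z_1,\dots,Z_n$ be independent random vectors in $\mathbb R^N$ with $|Z_i|\le R$. Suppose that each takes at most $m$ values and that $\sum_i\mathbb P(Z_i\ne0)\le m$. Then $S=\sum_i(Z_i-\mathbb EZ_i)$ can be coupled with a centred Gaussian vector $G$ of the same covariance so that*
$$\|\langle a,S-G\rangle\|_p\le KR\,|a|\,p^{5/2}\qquad\text{for all }a\in\mathbb R^N\text{ and }p\ge\log m.$$

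*Proof.* By scaling, let $R=1/2$.

*Embedding.* Encode the value $0$ of $Z_i$ by the single bit 0. Encode each other value by the bit 1 followed by $J=\lceil\log_2m\rceil$ further bits. We generate these bits in order from independent Brownian motions $B_i$, one for each $i$. If the next bit has conditional probability $q$ of being 1, run the increments of $B_i$ from the starting point $q$ until $0$ or $1$ is hit. The exit point is the bit.

During this stage, let $v_i(t)$ be the conditional mean of $Z_i$ given the previous bits and a next bit 1, minus the corresponding mean for a next bit 0. Stages with $q\in\{0,1\}$ take no time. After the time $\tau_i$ at which the word is complete, put $v_i(t)=0$. Then $|v_i(t)|\le1$, and telescoping the conditional means gives
$$Z_i-\mathbb EZ_i=\int_0^\infty v_i(t)\,dB_i(t).$$

The duration $\sigma$ of a stage satisfies
$$\mathbb E[e^\sigma;\text{ exit at }1]=\frac{\sin(\sqrt2\,q)}{\sin\sqrt2}\le1\wedge2q,\qquad\mathbb E[e^\sigma;\text{ exit at }0]\le1.$$
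Hence $\mathbb Ee^{\tau_i}\le1+2^{J+1}\mathbb P(Z_i\ne0)$. Markov's inequality for $e^{\tau_i}-1$ gives
$$\rho(t):=\sum_i\mathbb P(\tau_i>t)\le\frac{4m^2}{e^t-1}.\tag{B.2}$$

*The Gaussian vector.* Put $A_t=\sum_iv_i(t)v_i(t)^\top$, so that $\|\mathbb EA_t\|_{op}\le\rho(t)$. On an extension of the probability space there is an $N$-dimensional Brownian motion $\tilde B$ with $S=\int_0^\infty A_t^{1/2}\,d\tilde B_t$. Define
$$G=\int_0^\infty(\mathbb EA_t)^{1/2}\,d\tilde B_t.$$
This vector is Gaussian, with covariance $\int_0^\infty\mathbb EA_t\,dt=\operatorname{Cov}S$.

*The error.* Let $D_t=\|A_t^{1/2}-(\mathbb EA_t)^{1/2}\|_{op}$. For continuous martingales and $p\ge2$, the Burkholder–Davis–Gundy inequality holds with constant $K\sqrt p$ [1]. Together with Minkowski's inequality, it gives
$$\|\langle a,S-G\rangle\|_p\le K\sqrt p\,|a|\Big(\int_0^\infty\|D_t\|_p^2\,dt\Big)^{1/2}.\tag{B.3}$$
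By Lemma B.1, $\|D_t\|_{2p}\le K\sqrt p\log(e+\rho(t))$. Since $\rho(t)\le4e^{2p}/t$, the integral over $[0,8p]$ is at most $Kp^4$.

For $t\ge8p$, (B.2) gives $\rho(t)\le e^{-t/2}$. On the event $\{\max_i\tau_i\le t\}$ we have $A_t=0$ and hence $D_t\le\rho(t)^{1/2}$. Its complement has probability at most $\rho(t)$. By the Cauchy–Schwarz inequality,
$$\|D_t\|_p\le\rho(t)^{1/2}+\|D_t\|_{2p}\,\rho(t)^{1/(2p)}\le K\sqrt p\,e^{-t/(4p)}.$$
So the integral over $[8p,\infty)$ is at most $Kp^2$. Inserting both bounds in (B.3) completes the proof. ∎

## References

[1] Barlow, M.T. and Yor, M. (1982). Semi-martingale inequalities via the Garsia–Rodemich–Rumsey lemma, and applications to local times. *J. Funct. Anal.* **49** 198–229.

[2] Billingsley, P. (1999). *Convergence of Probability Measures*, 2nd ed. Wiley.

[3] Borell, C. (1974). Convex measures on locally convex spaces. *Ark. Mat.* **12** 239–252.

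[4] Borisov, I.S. (1982). Approximation of empirical fields that are constructed from vector observations with dependent coordinates. *Sibirsk. Mat. Zh.* **23**(5) 31–41.

[5] Bücher, A., Choi, Y., Effertz, K. and Volgushev, S. (2026). Empirical tail dependence functions in high dimensions: uniform linearizations and inference. arXiv:2604.00585.

[6] Bücher, A. and Dette, H. (2013). Multiplier bootstrap of tail copulas with applications. *Bernoulli* **19** 1655–1687.

[7] Bücher, A., Segers, J. and Volgushev, S. (2014). When uniform weak convergence fails: empirical processes for dependence functions and residuals via epi- and hypographs. *Ann. Statist.* **42** 1598–1634.

[8] Dedecker, J., Merlevède, F. and Rio, E. (2014). Strong approximation of the empirical distribution function for absolutely regular sequences in $\mathbb R^d$. *Electron. J. Probab.* **19** 1–56.

[9] de Haan, L. and Ferreira, A. (2006). *Extreme Value Theory: An Introduction*. Springer.

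[10] Dümbgen, L. (1993). On nondifferentiable functions and the bootstrap. *Probab. Theory Related Fields* **95** 125–140.

[11] Einmahl, J.H.J., Krajina, A. and Segers, J. (2012). An M-estimator for tail dependence in arbitrary dimensions. *Ann. Statist.* **40** 1764–1793.

[12] Eldan, R., Mikulincer, D. and Zhai, A. (2020). The CLT in high dimensions: quantitative bounds via martingale embedding. *Ann. Probab.* **48** 2494–2524.

[13] Fang, Z. and Santos, A. (2019). Inference on directionally differentiable functions. *Rev. Econ. Stud.* **86** 377–412.

[14] Huang, X. (1992). *Statistics of Bivariate Extreme Values*. Ph.D. thesis, Tinbergen Institute.

[15] Khatri, C.G. (1967). On certain inequalities for normal distributions and their applications to simultaneous confidence bounds. *Ann. Math. Statist.* **38** 1853–1867.

[16] Komlós, J., Major, P. and Tusnády, G. (1975). An approximation of partial sums of independent RV's, and the sample DF. I. *Z. Wahrsch. Verw. Gebiete* **32** 111–131.

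[17] Massart, P. (1989). Strong approximation for multivariate empirical and related processes, via KMT constructions. *Ann. Probab.* **17** 266–291.

[18] Matoušek, J., Nikolov, A. and Talwar, K. (2020). Factorization norms and hereditary discrepancy. *Int. Math. Res. Not.* **2020** 751–780.

[19] Schmidt, R. and Stadtmüller, U. (2006). Non-parametric estimation of tail dependence. *Scand. J. Statist.* **33** 307–335.

[20] Tropp, J.A. (2012). User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.* **12** 389–434.

[21] Tusnády, G. (1977). A remark on the approximation of the sample DF in the multidimensional case. *Period. Math. Hungar.* **8** 53–55.

[22] van der Vaart, A.W. and Wellner, J.A. (1996). *Weak Convergence and Empirical Processes*. Springer.
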